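\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ax}{Ax}
\DeclareMathOperator{\Ray}{Ray}
\DeclareMathOperator{\ad}{ad}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newtheorem*{definit}{Definition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}

\title{Homomorphisms between mapping class groups of graphs with marked points.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the homomorphisms from finite index subgroups of $\Aut(F_n)$, and of its analogues with several marked points, to $\Out(F_m)$. Here $n\ge 7$, the rank $m$ is arbitrary, and injectivity is not assumed. Every such homomorphism is virtually obtained by lifting to a finite cover and gluing, along the marked points, a graph on which powers of Nielsen automorphisms act trivially. This is a counterpart for free groups of a positive answer to the question of Farb and Margalit on whether injections of mapping class groups are geometric.
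\end{abstract}

\section{Introduction}

Let $R$ be a finite connected graph of rank $n$ with $s$ marked points. The mapping class group $\Gamma_{n,s}$ of $R$ is the group of homotopy equivalences of $R$ that fix each marked point, modulo homotopy relative to these points. Thus
$$\Gamma_{n,0}=\Out(F_n),\qquad \Gamma_{n,1}=\Aut(F_n),\qquad \Gamma_{n,s}=F_n^{s-1}\rtimes\Aut(F_n).$$
The role of Dehn twists is played by the \emph{Nielsen automorphisms}, which multiply one element of a basis by another; see Section \ref{sec:twists}. Attaching a rose at each marked point embeds each of these groups in some $\Out(F_m)$, so we take $\Out(F_m)$ as the target of our homomorphisms.

Farb and Margalit asked whether every injection between mapping class groups of surfaces is geometric. Aramayona-Leininger-Souto \cite{ALS} showed that marked points make this question delicate: lifting to a cover and then forgetting some marked points can give an injection that sends pseudo-Anosov elements to multi-twists. They suggested that ``geometric'' might simply mean obtained by manipulating surfaces. Aramayona-Souto \cite{AS} and De Pool \cite{DP} confirmed this when the genus of the target is suitably bounded in terms of the genus of the source.

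For free groups, injections $\Out(F_n)\to\Out(F_m)$ were obtained from covers by Bogopol'skii-Puga \cite{BP}, in \cite{ALS}, and by Bridson-Vogtmann \cite{BV12}. The rigidity theorems in the literature also restrict the target. Bridson-Vogtmann \cite{BV03,BV12} and Kielak \cite{Kielak} used finite subgroups to control homomorphisms defined on the whole group. For instance, if $n\ge6$ and $n\ne m<\binom n2$, then every homomorphism $\Out(F_n)\to\Out(F_m)$ has image of order at most two \cite{Kielak}. For finite index subgroups and equal ranks, Farb-Handel \cite{FH} and Horbez-Wade \cite{HW} determined the commensurations of $\Out(F_n)$, and Bridson-Wade \cite{BW} those of $\Aut(F_n)$.

Our goal is a structure theorem that allows marked points, finite index subgroups, kernels, and a target of any rank. We begin with the examples. Let $\tilde R\to R$ be a finite cover, possibly disconnected or empty, and let $P$ be the preimage of the marked points. The elements of a finite index subgroup $\Gamma_0<\Gamma_{n,s}$ have lifts to $\tilde R$ that fix $P$ pointwise. Let $Y$ be a finite graph containing $P$ such that $\tilde R\cup_PY$ is connected. Extending the lifts by the identity on $Y$ gives a homomorphism
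\begin{equation}\label{eq:model}
\Gamma_0\to\Out\big(\pi_1(\tilde R\cup_PY)\big).
\end{equation}
This includes restriction to finite index subgroups, extension from a free factor, and diagonal actions on free products. It also includes forgetting marked points, since a component of $Y$ may be a single point.

\begin{definit}
A homomorphism defined on a finite index subgroup of $\Gamma_{n,s}$ is {\em inert} if it kills a non-trivial power of every Nielsen automorphism. A homomorphism \eqref{eq:model} is {\em induced by covering and gluing} if it is given on $\tilde R$ by the lifts above, and on $Y$ by an inert homomorphism to the group of homotopy equivalences of $Y$ up to homotopy relative to $P$.
\end{definit}

\begin{theorem}\label{main}
Let $n\ge7$ and $s\ge1$, and let $\Gamma<\Gamma_{n,s}$ have finite index. For every $m$, every homomorphism $\phi:\Gamma\to\Out(F_m)$ is induced by covering and gluing on a finite index subgroup of $\Gamma$.
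\end{theorem}

The theorem determines $\phi$ completely on suitable powers of Nielsen automorphisms. We do not prove that the inert part has finite image; see Question \ref{q}.

The idea of the proof is to recover the cover from the \emph{twists} $y\mapsto yg$, where $g$ ranges over a free factor $C$. The product of two commuting twists by the same element is conjugate to each of them. Formanek-Procesi \cite{FP} used this relation to show that $\Aut(F_n)$ is not linear. We use it to show that $\phi$ sends twists to products of twists, along finitely many homomorphisms from finite index subgroups of $C$ to $F_m$, and that these homomorphisms do not depend on $y$. They are the vertices of $\tilde R$.

Our second result says that the behaviour found in \cite{ALS} does not occur for free groups. It also records what remains of Theorem \ref{main} when there are no marked points to glue along.

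\begin{theorem}\label{properties}
Let $n\ge7$ and $s\ge0$, let $\Gamma<\Gamma_{n,s}$ have finite index, and suppose that $\phi:\Gamma\to\Out(F_m)$ is not inert.
\begin{enumerate}
\item If the image of $\gamma\in\Gamma$ in $\Out(F_n)$ grows exponentially, then so does $\phi(\gamma)$.
\item Either $\phi(\Gamma)$ virtually preserves the conjugacy class of a non-trivial proper free factor, or $\phi$ is virtually given by lifting to a connected cover and forgetting all marked points. In particular, if $s\ge1$ and $\phi$ is injective, then $\phi(\Gamma)$ contains no fully irreducible element.
\item If $s=0$, then $F_m$ can be identified with a finite index subgroup of $F_n$ so that each $\phi(\gamma)$ is the restriction of a representative of $\gamma$.
\end{enumerate}
\end{theorem}

The paper is organized as follows. Section \ref{sec:free} contains preliminaries on homomorphisms to free groups, and Section \ref{sec:unip} studies polynomially growing subgroups of $\Out(F_m)$. We apply this to twists in Section \ref{sec:twists} and construct the cover in Section \ref{sec:cover}. Theorem \ref{main} is proved in Section \ref{sec:glue}, and Theorem \ref{properties} in Section \ref{sec:prop}.

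\section{Homomorphisms to free groups}\label{sec:free}

Throughout, $G=F_m$ with $m\ge2$; for $m\le1$ every homomorphism to $\Out(F_m)$ is inert. We write $\ad(x)$ for the automorphism $z\mapsto xzx^{-1}$, and call a homomorphism \emph{non-abelian} if its image is.

Recall that roots in $G$ are unique and that commutation is transitive on $G\setminus\{1\}$. We also use Baumslag's lemma \cite{Baumslag}: if $a_1,\dots,a_k\in G$ are non-trivial, no two consecutive ones commute, and $b\in G$, then $a_1^q\cdots a_k^qb$ is non-trivial for large $q$. Indeed it converges to the attracting fixed point of $a_1$ in $\partial G$.

The following lemma is in the spirit of the test words of S.~V.~Ivanov \cite{Ivanov}.

\begin{lemma}\label{test}
Let $L$ be a finitely generated group and $f_1,\dots,f_k:L\to G$ non-abelian homomorphisms. There is a sequence $g_p\in[L,L]$ such that, for all large $p$ and all $i,j$:
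\begin{enumerate}
\item[(a)] $f_i(g_p)$ is not a proper power, and its translation length tends to infinity with $p$;
\item[(b)] if $f_i(g_p)$ commutes with a conjugate of $f_j(g_p)$, then $f_i$ and $f_j$ are conjugate;
\item[(c)] if $f_i(g_p)$ commutes with $f_j(g_p)$, then $f_i=f_j$.
\end{enumerate}
Moreover, if the $f_i$ are distinct, then every non-empty reduced word in the symbols $f_i(g),f_i(h)$ takes a non-trivial value for some $g,h\in L$.
\end{lemma}

\begin{proof}
No group is a finite union of cosets of infinite index subgroups \cite{Neumann}. Hence there is $a\in[L,L]$ with $f_i(a)\ne1$ for all $i$. For each $i$, the elements $u$ such that $f_i(u)$ commutes with $f_i(a)$ form a subgroup of infinite index. Call $u$ generic if it lies in none of these subgroups, and fix a generic $t$. For each $u\in L$ there is $z$ such that $z,zu,zt,zut$ are generic. So $L$ has a finite generating set $S$ such that $S\cup St$ consists of generic elements. List $\{t\}\cup S\cup St$ as $u_1,\dots,u_r$, and put
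$$a_{2l-1}=a,\qquad a_{2l}=u_lau_l^{-1},\qquad g_p=a_1^{p}a_2^{p^2}\cdots a_{2r}^{p^{2r}}.$$
Let $b_l$ be the conjugate of $a_l$ by the product of the first $l-1$ factors of $g_p$.

In a Cayley tree of $G$, the axes of non-commuting conjugates of the elements $f_i(a)$ have uniformly bounded overlap. Thus, up to an error independent of $p$, a fundamental domain in the axis of $f_i(g_p)$ is a concatenation of $2r$ segments. The $l$-th segment is the intersection with the axis of $f_i(b_l)$ and has length $p^l|f_i(a)|$, where $|\cdot|$ denotes translation length.

Suppose that $xf_j(g_p)x^{-1}$ commutes with $f_i(g_p)$. We get two decompositions of the same line. They agree up to bounded error, and corresponding segments lie on the same axis. Comparing lengths, corresponding segments have the same index $l$, and $|f_i(a)|=|f_j(a)|$. Since $2r\ge3$, the directions agree too. Hence for some $x'\in\langle f_i(g_p)\rangle x$, the homomorphism $f'=\ad(x')f_j$ agrees with $f_i$ on every $b_l$, and so on every $a_l$. For $u\in S$, the element $f_i(u)^{-1}f'(u)$ then commutes with both $f_i(a)$ and $f_i(tat^{-1})$, and is trivial. Thus $\ad(x')f_j=f_i$.

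This proves (b). Taking $i=j$ shows that $f_i(g_p)$ generates its centralizer, which gives (a). For (c), take $x=1$. At most one element conjugates $f_j$ to $f_i$, and for large $p$ it cannot be a non-trivial power of $f_i(g_p)$.

Finally, if $p'\gg p$ then by (a) no conjugate of $f_i(g_{p'})$ commutes with any $f_j(g_p)$. The last claim follows from Baumslag's lemma, taking for $g,h$ large powers of $g_p,g_{p'}$.
\end{proof}

Let $A$ be a finitely generated free group. A \emph{germ} on $A$ is a homomorphism from a finite index subgroup of $A$ to $G$, up to restriction to smaller finite index subgroups. By uniqueness of roots, two representatives agree wherever both are defined. Being injective, or non-abelian, does not depend on the representative. There are commuting actions of $G$ and $A$ on germs,
$$x\cdot f=\ad(x)\circ f,\qquad f\cdot u=f\circ\ad(u),$$
and $G$ acts freely on non-abelian germs. If $f(u)$ is defined, then $f\cdot u=f(u)\cdot f$.

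Let $\psi$ be a homomorphism from a finite index subgroup of $\Aut(A)$ to $\Out(G)$. A non-abelian germ $f$ is \emph{equivariant} if, for all $\gamma$ in some finite index subgroup $\Delta$, there is a representative $\sigma(\gamma)\in\Aut(G)$ of $\psi(\gamma)$ with $\sigma(\gamma)f=f\gamma$. Then $\sigma$ is unique, and hence a homomorphism. If $f$ is represented on a characteristic subgroup $N$, then the identity holds on all of $N$, and $\Delta$ preserves $\ker f$.

\begin{proposition}\label{injective}
Let $A$ have rank $4$. An equivariant germ on $A$ which is non-abelian on some proper free factor is injective.
\end{proposition}

\begin{proof}
Let $f,N,\Delta$ be as above, write $f_u=f\cdot u$, and choose $k\ge1$ with $u^k\in N$ for all $u\in A$. Call a free factor \emph{live} if $f$ is non-abelian on it.

Let $C$ be live, let $A=C*\langle x\rangle*D$, and let $1\ne b\in G$. The elements $c\in N\cap C$ for which $x\mapsto xc$, extended by the identity on $C*D$, lies in $\Delta$ form a finite index subgroup $L<C$. We claim that $f((xc)^k)$ fails to commute with $b$ for some $c\in L$. Apply Lemma \ref{test} to those $f_{x^i}|_L$ with $1\le i\le k$ that are non-abelian; the last one is. For $g=g_p$ we have
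$$f\big((xg^q)^k\big)=f_x(g)^qf_{x^2}(g)^q\cdots f_{x^k}(g)^qf(x^k).$$
After the trivial ones are deleted, consecutive elements $f_{x^i}(g)$ are equal or do not commute. So, as $q\to\infty$, the product converges to a fixed point of some $f_{x^i}(g)\ne1$. For large $p$ this point is not fixed by $b$, and the claim follows.

As $\Delta$ preserves $\ker f$, the claim shows that $f(x^k)\ne1$. If $C*\langle x,y\rangle$ is a free factor, then taking $b=f(y^k)$ shows likewise that $f([x^k,y^k])\neq1$. Thus every complement of a live factor of rank $2$ is live.

There is a live factor of rank $2$. Indeed, let $C$ be any live proper factor and $x$ as above. The elements $f((xc)^k)$, $c\in C$, are all non-trivial, and by the claim they do not all commute. So there are $c\in C$ and a basis element $z$ of $C$ such that $f((xc)^k)$ and $f((xcz)^k)$ do not commute. Then $\langle xc,z\rangle$ is live.

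An elementary Nielsen move changes only one element of a basis $x_1,\dots,x_4$, and hence leaves one of $\langle x_1,x_2\rangle$ and $\langle x_3,x_4\rangle$ unchanged. It follows that every free factor of rank $2$ is live.

Now write $A=C*\langle x_1,x_2\rangle$. The restrictions $f_u|_{N\cap C}$ are non-abelian and fall into finitely many conjugacy classes. Apply Lemma \ref{test} to them, on a sufficiently deep finite index subgroup of $C$, and take terms $a_1,b_1,a_2,b_2$ of the sequence with rapidly increasing indices. The automorphism $\gamma_q$ that fixes $C$ and sends $x_i$ to $a_i^qx_ib_i^q$ lies in $\Delta$. For $w\in N\setminus C$, the element $f(\gamma_qw)f(w)^{-1}$ is a non-empty product of $q$-th powers of elements $f_u(a_i)^{\pm1}$ and $f_u(b_i)^{\pm1}$, where $u$ runs over prefixes of $w$. Consecutive elements do not commute, except possibly at subwords $x_i^{\pm1}cx_i^{\mp1}$ of $w$ with $1\ne c\in C$.

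If $w\in\langle x_1,x_2\rangle$ there are no such subwords, so $f(\gamma_qw)\ne1$ for large $q$, and $f(w)\ne1$. Hence $f$ is injective on every free factor of rank $2$, and every $f_u$ is injective on $N\cap C$. For general $w$, choose the $a_i,b_i$ to commute with none of the finitely many $c$ that occur. Then the exceptional pairs do not commute either, and again $f(w)\ne1$.
\end{proof}

\begin{proposition}\label{unique}
Let $A$ have rank $4$, and let $f,f'$ be injective germs on $A$, equivariant for the same $\psi$. If they agree on a non-abelian subgroup, then $f=f'$.
\end{proposition}

\begin{proof}
Choose $N$ and $\Delta$ that work for both germs, with corresponding homomorphisms $\sigma,\sigma'$, and put $B=f(N)$ and $B'=f'(N)$. The non-trivial subgroups $B\cap xB'x^{-1}$ are finitely generated and form finitely many $B$-conjugacy classes, which $\sigma(\Delta)$ permutes.

Take an atoroidal fully irreducible $\gamma\in\Delta$. A non-trivial finitely generated subgroup of $A$ with $\gamma$-periodic conjugacy class carries the attracting lamination of $\gamma$, and therefore has finite index \cite[Propositions 1.6 and 2.4]{BFH97}. So $B\cap B'$ has finite index in $B$, and by symmetry in $B'$. Thus $\kappa=f^{-1}f'$ is a commensuration of $A$.

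Write $\sigma'(\gamma)=\ad(b_\gamma)\sigma(\gamma)$ for $\gamma\in\Delta$. Then $b_\gamma$ lies in the commensurator $\hat B$ of $B$ in $G$, and $\Delta$ acts on the finite set $\hat B/B$ by $xB\mapsto b_\gamma\sigma(\gamma)(x)B$. Shrinking $\Delta$, we may assume that $b_\gamma\in B$, so that
$$\kappa\gamma\kappa^{-1}=\ad\big(f^{-1}(b_\gamma)\big)\gamma .$$
Conjugation by $\kappa$ therefore injects $\Delta$ into $\Aut(A)$ without changing outer classes. The image contains a finite index subgroup of $\Inn(A)$, and so has finite index.

Every isomorphism between finite index subgroups of $\Aut(A)$ is conjugation by some $\beta\in\Aut(A)$ \cite[Theorem A]{BW}. Looking at inner automorphisms, we get $\kappa=\beta$. Finite index subgroups of $\Out(A)$ have trivial centralizer \cite{FH}, so $\beta$ is inner. It fixes a non-abelian subgroup pointwise, so it is trivial.
\end{proof}

We also need an abelian statement; compare Farb-Hensel \cite{FarbHensel}.

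\begin{lemma}\label{abelian}
Let $C$ be free of rank $3$, let $N<C$ be characteristic of finite index, and let $h:N\to\BR$ be a homomorphism invariant under a finite index subgroup of $\Aut(C)$. Then $h(c^k)=0$ whenever $c$ is primitive and $c^k\in N$.
\end{lemma}

\begin{proof}
Define $a:C/N\to\BR$ by $a(u)=h(uc^ku^{-1})$. Let $c,t,z$ be a basis. The homomorphism $h$ is invariant under a power of $t\mapsto tc^k$. This says that the following cochain on the Cayley graph of $C/N$ vanishes on closed paths: its value is $a(u)$ on the $t$-edge ending at $u$, and $0$ on the $c$- and $z$-edges. Hence
$$a(u)=b(u)-b(ut^{-1})$$
for a function $b$ invariant under right multiplication by $z$. In particular $a$ is orthogonal to all $t$-invariant functions.

This applies to every $t$ such that $c,t$ is part of a basis, and so to $z$ and to $t^{-1}zt$. Now $b$ is $z$-invariant and $u\mapsto b(ut^{-1})$ is $t^{-1}zt$-invariant. So $a$ is orthogonal to itself.
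\end{proof}

\section{Unipotent subgroups}\label{sec:unip}

We call a subgroup of $\Out(G)$ \emph{unipotent} if it acts trivially on $H_1(G;\BZ/3)$ and all its elements grow polynomially. These elements act unipotently on $H_1(G;\BZ)$ \cite{BFH05}. So if $\alpha\in\Aut(G)$ is a \emph{lift}, that is a representative, of one of them, then $G\rtimes_\alpha\BZ$ is residually torsion-free nilpotent and has unique roots. Hence
\begin{equation}\label{eq:roots}
\Fix(\alpha^k)=\Fix(\alpha)\qquad\text{for all }k\ge1.
\end{equation}
In particular, if $\alpha$ preserves an infinite cyclic subgroup, or fixes one of its two ends, then it fixes the subgroup pointwise.

Fix a finitely generated group $W$ and a homomorphism $\psi:W\to\Out(G)$ with unipotent image. We shall use the following remark several times.
\begin{itemize}
\item[$(*)$] Two homomorphisms $W\to\Aut(G)$ that lift $\psi$ and fix a maximal cyclic subgroup $Z$ pointwise differ by a homomorphism $W\to Z$. Hence they agree on $[W,W]$.
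\end{itemize}

By the Kolchin theorem of Bestvina-Feighn-Handel \cite[Theorem 1.1]{BFH05}, $W$ preserves a minimal non-trivial $G$-tree $T_G$ with trivial edge stabilizers and one orbit of edges, and acts trivially on the quotient graph. The vertex stabilizers are non-trivial proper free factors, and $W$ induces a unipotent group on each. We repeat the construction in one non-cyclic vertex stabilizer from each conjugacy class, and continue until only cyclic groups remain.

Call the subgroups so obtained, together with $G$ and all conjugates, \emph{pieces}. Each non-cyclic piece $H$ has a tree $T_H$, whose vertex stabilizers $G_v$ are pieces. The preimage of $\psi(W)$ in $\Aut(G)$ acts on the disjoint union of these trees and preserves each $G$-orbit of oriented edges. Also $G$ acts freely on the edges, with finitely many orbits. So every edge $e$ defines an \emph{edge lift}
$$\sigma_e:W\to\Aut(G),$$
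where $\sigma_e(w)$ is the lift of $\psi(w)$ that fixes $e$. We have $\sigma_{xe}=\ad(x)\sigma_e\ad(x)^{-1}$.

The boundary $\partial H$ is the disjoint union of the set of ends of $T_H$ and the sets $\partial G_v$ for $v\in T_H$. Thus the pieces whose boundary contains a given $p\in\partial G$ form a chain $G=H_0>\dots>H_k$, where either $H_k$ is cyclic or $p$ is an end of $T_{H_k}$.

The next notions are adapted from Feighn-Handel \cite{FeH}. A lift $\alpha$ that preserves a piece $H$ is \emph{principal on $H$} if it fixes at least three points of $\partial H$. It is \emph{principal} if it is principal on $G$. For $\theta=\psi(w)$:
\begin{itemize}
\item an \emph{axis} of $\theta$ is a maximal cyclic subgroup fixed pointwise by two distinct principal lifts of $\theta$;
\item an \emph{eigenray} of $\theta$ is a point of $\partial G\setminus\partial\Fix(\alpha)$ fixed by a principal lift $\alpha$ of $\theta$.
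\end{itemize}
We write $\Ax(\theta)$ and $\Ray(\theta)$ for the sets of $G$-orbits of axes and of eigenrays. They depend only on $\theta$. To avoid confusion, the axis of a hyperbolic isometry of $T_H$ will be called its \emph{line}.

\begin{lemma}\label{principal}
A lift $\alpha$ that preserves a piece $H$ fixes at least two points of $\partial H$. It is principal on $H$ if and only if it fixes an edge of $T_{H'}$ for some piece $H'\le H$. In particular, the principal lifts of $\psi(w)$ are exactly the $\sigma_e(w)$.
\end{lemma}

\begin{proof}
We use induction on the rank, the cyclic case being clear. If $\alpha$ is hyperbolic on $T_H$, then its fixed points in $\partial H$ are the two ends of its line. If it fixes exactly one vertex $v$, then they all lie in $\partial G_v$. If it fixes an edge, then it preserves both adjacent vertex stabilizers and has at least four fixed points.
\end{proof}

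Fixed subgroups are finitely generated \cite{Gersten87}, so $\partial\Fix(\alpha)\cap\partial H=\partial(\Fix(\alpha)\cap H)$. We deduce:
\begin{itemize}
\item[$(**)$] If a principal lift is hyperbolic on $T_H$, then either both ends of its line are eigenrays, or this line is also the line of an element of $H$.
\end{itemize}

Let $Z<G$ be maximal cyclic. Either $Z=G_v$ for a vertex $v$, or $Z$ is hyperbolic on some $T_H$. The \emph{base edges} of $Z$ are the edges at $v$ in the first case, and the edges on the line of $Z$ in the second. A pair $(e,v)$, where $v$ is an endpoint of the edge $e$, is \emph{terminal} for $w$ if $\sigma_e(w)$ is not principal on $G_v$.

\begin{lemma}\label{descent}
Let $w\in W$ and $\theta=\psi(w)$.
\begin{enumerate}
\item[(a)] If the conjugacy class of $Z$ is $\theta$-periodic and $e$ is a base edge of $Z$, then $\sigma_e(w)$ fixes $Z$ pointwise.
\item[(b)] Let a principal lift $\alpha$ of $\theta$ fix $p\in\partial G$. Either $\alpha=\sigma_e(w)$ and $p\in\partial G_v$ for a terminal pair $(e,v)$, or $\alpha$ fixes pointwise a ray towards $p$ in some $T_H$. In the second case $p\in\partial\Fix(\alpha)$.
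\item[(c)] The sets $\Ax(\theta)$ and $\Ray(\theta)$ are finite, and $\Ax(\theta)$ is empty only if $\theta=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is clear if $Z$ is a piece. Otherwise some lift of a power of $\theta$ fixes $Z$ pointwise and translates its line. Taking a further power and composing with an element of $Z$, we make it fix $e$. So a power of $\sigma_e(w)$ fixes $Z$, and \eqref{eq:roots} applies.

(b) The lift $\alpha$ preserves the chain $H_0>\dots>H_k$ of $p$. Let $j$ be the last index such that $\alpha$ is principal on $H_j$. If $j<k$, then $H_{j+1}=G_v$, and $v$ cannot be the only fixed vertex in $T_{H_j}$. So $\alpha$ fixes an edge $e$ at $v$, and $(e,v)$ is terminal. If $j=k$, then $\alpha$ is elliptic on $T_{H_k}$ and fixes a ray towards $p$. The edges of such a ray have the form $x_ie$ with $x_i\in\Fix(\alpha)$, and $x_i\to p$.

(c) At most one lift fixes a given $Z$ together with a ray in its line. So by (b), every eigenray and every end of an axis is one of the two fixed points in $\partial G_v$ of a terminal pair. This gives finiteness.

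Suppose that there is no axis. We show by induction that the lifts $\sigma_e(w)$ for $e\subset T_H$ all coincide, and so restrict to the identity on $H$. It suffices to compare the edges at one vertex $v$. If $G_v$ is cyclic, then their lifts fix $G_v$, and so coincide. Otherwise, by induction, a principal lift $\rho$ is the identity on $G_v$. For $e$ at $v$ we have $\sigma_e(w)=\ad(x)\rho$ with $x\in G_v$. Both lifts fix $x$, so $x=1$.
\end{proof}

The next proposition says that multiplying by a commuting commutator destroys neither axes nor eigenrays.

\begin{proposition}\label{commuting}
Suppose that $W=W_1\times W_2$, $w_1\in W_1$ and $w_2\in[W_2,W_2]$, and put $\theta_i=\psi(w_i)$. Then
$$\Ax(\theta_1)\subset\Ax(\theta_1\theta_2)\qquad\text{and}\qquad\Ray(\theta_1)\subset\Ray(\theta_1\theta_2)\setminus\Ray(\theta_2).$$
\end{proposition}

\begin{proof}
If $(e,v)$ is terminal for $w_1$, then $\sigma_e(W_2)$ preserves the pair of fixed points of $\sigma_e(w_1)$ in $\partial G_v$.

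Let $Z$ be an axis of $\theta_1$. Since $W_2$ permutes the finite set $\Ax(\theta_1)$, the class of $Z$ is $W_2$-periodic. Every principal lift of $\theta_1$ that fixes $Z$ has the form $\sigma_e(w_1)$, where $\sigma_e(W_2)$ fixes $Z$. In the first case of Lemma \ref{descent}(b) this follows from the previous paragraph, and in the second case from Lemma \ref{descent}(a). Choose such edges $e,e'$ with $\sigma_e(w_1)\ne\sigma_{e'}(w_1)$. By $(*)$ we have $\sigma_e(w_2)=\sigma_{e'}(w_2)$. So $\sigma_e(w_1w_2)$ and $\sigma_{e'}(w_1w_2)$ are distinct principal lifts fixing $Z$.

Let $p$ be an eigenray of $\theta_1$. It is fixed by $\alpha=\sigma_e(w_1)$ for a terminal pair $(e,v)$, with $p\in\partial G_v\setminus\partial\Fix(\alpha)$. It is not an end of a cyclic subgroup, since $\alpha$ would fix that subgroup. So $p$ is an end of some $T_H$ with $H\le G_v$. As $\alpha$ is not principal on $G_v$, it is hyperbolic on $T_H$.

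The group $\sigma_e(W_2)$ preserves the line of $\alpha$, and acts on it by translations because it commutes with $\alpha$. Hence $\beta=\sigma_e(w_2)$ fixes the line pointwise, and $p\in\partial\Fix(\beta)$. No other lift of $\theta_2$ fixes $p$, so $p$ is not an eigenray of $\theta_2$. The principal lift $\alpha\beta$ is hyperbolic with the same line as $\alpha$, so by $(**)$ the point $p$ is an eigenray of $\theta_1\theta_2$.
\end{proof}

A \emph{twisting pair} $(\sigma,f)$ consists of an edge lift $\sigma$ and a homomorphism $f:W\to G$ whose image is fixed pointwise by $\sigma(W)$, such that $\ad(f)\sigma:w\mapsto\ad(f(w))\sigma(w)$ is also an edge lift.

\begin{proposition}\label{structure}
Put $K=[W,W]$. Suppose that for every $g\in K$, the element $\psi(g)$ has no eigenrays, and every class in $\Ax(\psi(g))$ has a finite $W$-orbit. Then there is a set $\mathcal P$ of twisting pairs, consisting of finitely many $G$-conjugacy classes, with the following properties.
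\begin{enumerate}
\item[(a)] For $g\in K$, a maximal cyclic subgroup $Z$ is an axis of $\psi(g)$ if and only if $1\ne f(g)\in Z$ for some $(\sigma,f)\in\mathcal P$.
\item[(b)] Let $K_0\le K$ be finitely generated. The restrictions to $K_0$ of any two edge lifts are joined by a chain in which consecutive terms are the restrictions of $\sigma$ and $\ad(f)\sigma$, in some order, for some $(\sigma,f)\in\mathcal P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Say that an edge is \emph{below} $v$ if it lies in $T_H$ for a piece $H\le G_v$. We claim that for each edge $e$ with endpoint $v$ one of the following holds:
\begin{enumerate}
\item[(A)] $\sigma_e(W)$ fixes a cyclic piece contained in $G_v$;
\item[(B)] every finitely generated subgroup of $\sigma_e(K)$ fixes an edge below $v$;
\item[(C)] $\sigma_e=\ad(f)\sigma_{e'}$ for a twisting pair $(\sigma_{e'},f)$, with $e'$ below $v$ and $f(W)\le G_v$.
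\end{enumerate}
Let $H\le G_v$ be a minimal piece preserved by $\sigma_e(W)$. If $H$ is cyclic we have (A). Otherwise $\sigma_e(W)$ fixes no vertex of $T_H$.

Suppose first that all elements of $\sigma_e(K)$ are elliptic on $T_H$. By Serre's lemma each finitely generated subgroup fixes a vertex. If one of them fixed only one vertex, this would be the unique fixed vertex of the normal subgroup $\sigma_e(K)$, and $\sigma_e(W)$ would fix it. So (B) holds.

Suppose now that $\sigma_e(g)$ is hyperbolic on $T_H$ for some $g\in K$, with line $\ell$. By $(**)$, $\ell$ is the line of a maximal cyclic subgroup $Z$, which $\sigma_e(g)$ fixes. By Lemma \ref{descent}(a), so does the elliptic lift $\sigma_{e'}(g)$ for $e'\subset\ell$. Thus $Z$ is an axis of $\psi(g)$, and its class is $W$-periodic. By the same lemma, $\sigma_{e'}(W)$ fixes $Z$, and hence fixes $\ell$ pointwise. So all edges of $\ell$ have the same edge lift.

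This lift $\sigma$ does not depend on $g$: if the lines of two hyperbolic isometries share no edge, then their product is hyperbolic and its line shares an edge with each. Write $\sigma_e(w)=\ad(f(w))\sigma(w)$, with $f(w)\in H$. The edge $\sigma_e(w)e'=f(w)e'$ lies on the line of $\sigma_e(wgw^{-1})$, so its edge lift is $\sigma$. This means that $\sigma(W)$ fixes $f(w)$. It follows that $f$ is a homomorphism, and (C) holds.

For each $G$-orbit of pairs $(e,v)$ satisfying (C), choose a twisting pair as in (C). Let $\mathcal P$ be the set of conjugates of the chosen pairs.

(a) If $f(g)\ne1$, then it is fixed by the distinct principal lifts $\sigma(g)$ and $\ad(f(g))\sigma(g)$. Conversely, suppose that $Z$ is an axis of $\psi(g)$ containing no non-trivial $f(g)$. We show that every principal lift $\alpha$ fixing $Z$ equals $\sigma_e(g)$ for some $e$ such that $\sigma_e(W)$ fixes $Z$. By $(*)$ there is then only one such lift, a contradiction.

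Apply Lemma \ref{descent}(b) to an end of $Z$. In the second case we may take a base edge. In the first case $\alpha=\sigma_e(g)$ for a terminal pair $(e,v)$, and $\Fix(\alpha)\cap G_v=Z$. Here (B) is impossible, as $\alpha$ is not principal on $G_v$. For the same reason (C) would give $1\ne f(g)\in Z$. So (A) holds, and the cyclic piece is $Z$.

(b) We show by induction on the rank of $H$ that the edges of all trees $T_{H'}$ with $H'\le H$ are joined by such chains. Let $v$ be a vertex of $T_H$. If $G_v$ is cyclic, then the lifts of the edges at $v$ agree on $K$ by $(*)$. Otherwise every edge at $v$ is joined to an edge below $v$. This is clear in cases (B) and (C). In case (A), apply $(*)$ with a base edge of the cyclic piece.
\end{proof}

\section{Twists}\label{sec:twists}

From now until the end of Section \ref{sec:glue}, $\phi:\Gamma\to\Out(G)$ is as in Theorem \ref{main} and $F=F_n$. Take $R$ to be a rose at the first marked point, with an edge $t_i$ coming in from each of the other marked points. Then $\Gamma_{n,s}$ is the group of automorphisms of $F*\langle t_2,\dots,t_s\rangle$ that preserve $F$ and each coset $t_iF$.

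A \emph{basis} $X$ consists of a basis $X_0$ of $F$ and one element from each $t_iF$. For $y\in X$ and $g\in\langle X_0\setminus\{y\}\rangle$, define
$$\tau^X_y(g):\quad y\mapsto yg,\qquad x\mapsto x\ \text{ for }x\in X\setminus\{y\}.$$
We call the homomorphism $\tau_y=\tau_y^X$ a \emph{twist}. It depends only on $y$ and on the subgroup $\langle X\setminus\{y\}\rangle$. The \emph{Nielsen automorphisms} are the elements $\tau_y^X(x)$ with $x\in X_0\setminus\{y\}$; in $\Out(F)$ they are the images of these. If $y\in X_0$ and $X'$ is obtained by replacing another letter $x$ with $xy^{-1}$, then
\begin{equation}\label{eq:FP}
\tau_y^{X'}(g)=\tau^X_y(g)\tau^X_x(g)\qquad\text{for }g\in\langle X_0\setminus\{x,y\}\rangle,
\end{equation}
and the images of this subgroup under $\tau^X_x$ and $\tau^X_y$ commute.

Choose $\Gamma_1\le\Gamma$ normal of finite index in $\Gamma_{n,s}$ such that $\phi(\Gamma_1)$ acts trivially on $H_1(G;\BZ/3)$. The \emph{conjugates} of $\phi$ are the homomorphisms $\delta\mapsto\phi(\gamma\delta\gamma^{-1})$ on $\Gamma_1$, where $\gamma$ runs over coset representatives of $\Gamma_1$. Summing a conjugacy invariant of $\Out(G)$ over the conjugates of $\phi$ gives a function on $\Gamma_1$ that is invariant under conjugation by all of $\Gamma_{n,s}$.

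There are finitely many twists up to conjugacy, so we can fix a characteristic finite index subgroup $N<F$ such that $\tau(g)\in\Gamma_1$ for every twist $\tau$ and every $g\in N$ in its domain. A free factor $C<F$ is \emph{small} if it has rank $2$, $3$ or $4$. We put $N_C=N\cap C$ and $K_C=[N_C,N_C]$. A \emph{twist on $C$} is a twist $\tau_y^X$ such that $X$ contains a basis of $C$ and $y\notin C$. Since $n\ge7$, the set $X_0\setminus C$ then has at least three elements.

The proof of the next lemma follows an argument of Gersten \cite{Gersten94} for CAT(0) translation lengths.

\begin{lemma}\label{PG}
If $C$ is small and $\tau_x^X,\tau_y^X$ are distinct twists on $C$, then the image under $\phi$ of $\tau^X_x(N_C)\times\tau^X_y(N_C)$ is unipotent.
\end{lemma}

\begin{proof}
We use the following facts from \cite[\S3.1 and Corollary 3.3.1]{BFH00}. The set $\mathcal L(\theta)$ of attracting laminations of $\theta$ and of $\theta^{-1}$ is finite, and is empty exactly when $\theta$ grows polynomially. The stabilizer of an attracting lamination $\Lambda$ has an epimorphism $PF_\Lambda$ to $\BZ$, which is non-zero at $\theta$ exactly when $\Lambda\in\mathcal L(\theta)$.

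The map $PF_\Lambda$ is determined up to sign by its kernel. Extend it homogeneously to elements having a power in the stabilizer, and put
$$Q(\theta)=\sum_{\Lambda\in\mathcal L(\theta)}PF_\Lambda(\theta)^2 .$$
This is a conjugacy invariant. A finitely generated abelian subgroup permutes $\mathcal L(\theta)$ for each of its elements $\theta$, so $Q$ restricts on it to a positive semi-definite quadratic form. Let $q$ be the sum of $Q$ over the conjugates of $\phi$.

Let $g\in N_C$, let $y_1,y_2,y_3\in X_0\setminus C$ be distinct, and put $\delta_i=\tau^X_{y_i}(g)$. By \eqref{eq:FP} and its analogue with three factors, the elements $\delta_i$, $\delta_i\delta_j$ and $\delta_1\delta_2\delta_3$ are all conjugate in $\Gamma_{n,s}$. Hence
$$q(\delta_1)=q(\delta_1\delta_2\delta_3)=\sum_{i<j}q(\delta_i\delta_j)-\sum_iq(\delta_i)=0 .$$
Finally, $q$ vanishes on a product of commuting elements on which it vanishes. By \eqref{eq:FP} this covers the letters of $X\setminus X_0$, and then the whole direct product.
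\end{proof}

\begin{proposition}\label{axes}
Let $C$ be small and $g\in K_C$. There is a set $\Ax(g)$ such that, for every twist $\tau=\tau_y^X$ on $C$,
$$\Ray(\phi\tau(g))=\emptyset\qquad\text{and}\qquad\Ax(\phi\tau(g))\subset\Ax(g),$$
with equality if $y\in X_0$. We have $\Ax(cgc^{-1})=\Ax(g)$ for all $c\in C$. Moreover, Proposition \ref{structure} applies to the restriction of $\phi\tau$ to any finite index subgroup of $N_C$.
\end{proposition}

\begin{proof}
Let $x,y\in X_0\setminus C$ be distinct, and put $\theta_1=\phi\tau_x(g)$ and $\theta_2=\phi\tau_y(g)$. Proposition \ref{commuting}, used in both orders, gives
\begin{equation}\label{eq:union}
\Ray(\theta_1)\sqcup\Ray(\theta_2)\subset\Ray(\theta_1\theta_2),\qquad \Ax(\theta_1)\cup\Ax(\theta_2)\subset\Ax(\theta_1\theta_2).
\end{equation}
The same holds for every conjugate of $\phi$. By \eqref{eq:FP} the elements $\tau_x(g)$, $\tau_y(g)$ and $\tau_x(g)\tau_y(g)$ are conjugate. So, summed over the conjugates of $\phi$, the three sets of eigenrays have the same size, and so do the three sets of axes. Hence there are no eigenrays, and $\Ax(\theta_1)=\Ax(\theta_1\theta_2)=\Ax(\theta_2)$.

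Any two bases containing a given basis of $C$ are related by elementary moves on the letters outside $C$: inverting a letter of $X_0$, or multiplying a letter on the right by another letter of $X_0^{\pm1}$. A move leaves $\tau_y^X$ unchanged for some $y\in X_0\setminus C$. So the set of axes is also independent of $X$, and we call it $\Ax(g)$. If $x\in X\setminus X_0$, then \eqref{eq:union} still holds, and \eqref{eq:FP} gives the claims for $\tau_x$.

If $X'$ is obtained by replacing $y$ with $yc$, then $\tau_y^X(cgc^{-1})=\tau^{X'}_{yc}(g)$. This gives the invariance under conjugation. Finally, $\tau_y(N_C)$ commutes with $\tau_z(g)$ for some $z\in X_0\setminus C$, so it permutes the finite set $\Ax(g)$.
\end{proof}

We will recognize inert homomorphisms by the following criterion.

\begin{lemma}\label{inert}
Let $\psi$ be a homomorphism from a finite index subgroup of $\Gamma_{n,s}$ to some $\Out(F_l)$. Suppose that for every free factor $C$ of rank $3$ and every twist $\tau$ on $C$, the map $\psi\tau$ is abelian on a finite index subgroup of $C$. Then $\psi$ is inert.
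\end{lemma}

\begin{proof}
Since $\Out(F_l)$ is virtually torsion-free, some characteristic finite index subgroup of $C$ has image $M\cong\BZ^r$. Let $\Aut(C)$ act trivially on the other letters of the basis. A finite index subgroup of $\Aut(C)$ then normalizes $M$ through $\psi$. Solvable subgroups of $\Out(F_l)$ are virtually abelian \cite{BFH04}, so each element acts on $M$ with finite order. Torsion subgroups of $GL_r(\BZ)$ are finite, so a finite index subgroup of $\Aut(C)$ acts trivially. Now apply Lemma \ref{abelian} to the coordinates of $M$.
\end{proof}

\section{The cover}\label{sec:cover}

For a small factor $C$, let $\Phi(C)$ be the set of non-abelian germs on $C$ that have a representative $f:L\to G$, with $L\le N_C$, such that for each $g\in[L,L]$ the element $f(g)$ is trivial or lies in a subgroup whose class is in $\Ax(g)$. By Proposition \ref{axes}, both $G$ and $C$ act on $\Phi(C)$. If $\gamma\in\Gamma$ and $\alpha$ is a lift of $\phi(\gamma)$, then $\gamma\tau_y^X(g)\gamma^{-1}=\tau_{\gamma y}^{\gamma X}(\gamma g)$, and therefore
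\begin{equation}\label{eq:natural}
\alpha\circ\Phi(C)\circ\gamma^{-1}=\Phi(\gamma C).
\end{equation}
Let $\Omega(C)\subset\Phi(C)$ be the set of injective germs.

\begin{proposition}\label{local}
The set $\Phi(C)$ consists of finitely many $G$-orbits, and equals $\Omega(C)$ if $C$ has rank $2$ or $3$. If $C\le A$ are small, then restriction is a bijection $\Omega(A)\to\Omega(C)$.
\end{proposition}

\begin{proof}
Let $C\le A$ be small, possibly equal. Take a twist $\tau_y^X$ on $A$ with $y\in X_0$, and apply Proposition \ref{structure} to $W=N_A$. We claim that $\Phi(C)$ consists of the non-abelian restrictions to $C$ of the homomorphisms occurring in $\mathcal P$.

These restrictions belong to $\Phi(C)$ by Proposition \ref{structure}(a). Conversely, let $f_1,\dots,f_k$ represent their conjugacy classes, and let $f:L\to G$ represent an element of $\Phi(C)$. Apply Lemma \ref{test} to $f,f_1,\dots,f_k$ on $L$. The non-trivial element $f(g_p)$ lies in an axis, so it commutes with a conjugate of some $f_i(g_p)$. Hence $f$ is conjugate to $f_i$.

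The claim gives finiteness, and shows that every element of $\Phi(C)$ extends to an element of $\Phi(A)$. Now let $A$ have rank $4$, and embed $\Aut(A)$ in $\Gamma_{n,s}$ using a basis. By \eqref{eq:natural} and finiteness, all elements of $\Phi(A)$ are equivariant for the restriction of $\phi$. If $C\ne A$, the extension of an element of $\Phi(C)$ is injective by Proposition \ref{injective}, and unique by Proposition \ref{unique}. The case of ranks $2$ and $3$ follows by enlarging $A$.
\end{proof}

\begin{proposition}\label{global}
There is a set $\Omega$ of germs on $F$, invariant under $G$ and $F$, such that restriction $\Omega\to\Omega(C)$ is a bijection for every small $C$. If $\gamma\in\Gamma$ and $\alpha$ is a lift of $\phi(\gamma)$, then $\alpha\circ\Omega\circ\gamma^{-1}=\Omega$.
\end{proposition}

\begin{proof}
Fix a basis $x_1,\dots,x_n$ of $F$, and let $F_I$ be the factor spanned by the $x_i$ with $i\in I$. The poset of subsets $I$ with $2\le|I|\le4$ is a rank selection of a Boolean lattice. It is therefore shellable of dimension two, and simply connected \cite{Bjorner}. Let $\Omega$ be the set of families $\omega_I\in\Omega(F_I)$ that are compatible with restriction. By Proposition \ref{local}, each projection $\Omega\to\Omega(F_I)$ is a bijection. In particular $G$ acts freely on $\Omega$, with finitely many orbits.

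Let $x_i$ act on $\Omega$ through its action on $\Omega(F_I)$, for any $I$ containing $i$. This does not depend on $I$, as such sets form a connected poset. We obtain a right action of the free group $F$ commuting with $G$, and each projection is $F_I$-equivariant. For $\omega\in\Omega$, the equation
$$\omega\cdot u=f_\omega(u)\cdot\omega$$
defines a homomorphism $f_\omega$ to $G$ on the finite index subgroup $\{u\mid\omega\cdot u\in G\cdot\omega\}$. It restricts to the germ $\omega_I$ on $F_I$, and $\omega\mapsto f_\omega$ commutes with the actions of $G$ and $F$. So we may regard $\Omega$ as a set of germs on $F$.

This set does not depend on the basis. Invariance under permutations and inversions is clear. If $x_1$ is replaced by $x_1x_2$, identify the two sets of families through $\Omega(F_{\{2,3\}})$. The identification preserves $\omega_I$ whenever $1\notin I$. It also preserves $\omega_{\{1,2\}}$, since the factor $F_{\{1,2,3\}}$ is unchanged. Hence it respects the actions of all the $x_i$, and gives the same germs $f_\omega$. Both claims now follow, the second using \eqref{eq:natural}.
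\end{proof}

If $\Omega$ is empty, then $\Phi(C)$ is empty for every $C$ of rank $3$. Propositions \ref{structure}(a) and \ref{axes} and Lemma \ref{descent}(c) then show that $\phi\tau$ kills $K_C$ for every twist $\tau$ on $C$. So $\phi$ is inert by Lemma \ref{inert}, and Theorem \ref{main} holds with $\tilde R$ empty. We assume from now on that $\Omega\ne\emptyset$.

The set $V=F\sqcup Ft_2^{-1}\sqcup\dots\sqcup Ft_s^{-1}$ is the vertex set of the universal cover of $R$. Put
$$\hat\Omega=\Omega\times_FV\supset\Omega .$$
Joining $\eta y^{-1}$ to $\eta$, for all $\eta\in\Omega$ and all $y$ in the standard basis, gives a covering graph $\hat R\to R$ with vertex set $\hat\Omega$. The group $G$ acts freely on $\hat R$, and the cover we want is the finite graph
$$\tilde R=G\backslash\hat R,\qquad\text{with}\qquad P=G\backslash\hat\Omega .$$

The group of pairs $(\gamma,\alpha)$, with $\gamma\in\Gamma$ and $\alpha$ a lift of $\phi(\gamma)$, acts on $\hat\Omega$ by
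\begin{equation}\label{eq:action}
\eta v\mapsto(\alpha\eta\gamma^{-1})\gamma(v)\qquad(\eta\in\Omega,\ v\in V).
\end{equation}
Choose $\Gamma_0\le\Gamma_1$ normal of finite index in $\Gamma_{n,s}$ and acting trivially on $P$. For $\xi\in\hat\Omega$ and $\gamma\in\Gamma_0$, let $\sigma_\xi(\gamma)$ be the unique lift $\alpha$ such that $(\gamma,\alpha)$ fixes $\xi$. Each $\sigma_\xi$ is a homomorphism. Define $c_{\xi'\xi}(\gamma)\in G$ by $\sigma_{\xi'}(\gamma)=\ad(c_{\xi'\xi}(\gamma))\sigma_\xi(\gamma)$. Then
\begin{equation}\label{eq:cocycle}
c_{\xi''\xi}=c_{\xi''\xi'}c_{\xi'\xi},\qquad c_{\xi'\xi}(\gamma\delta)=c_{\xi'\xi}(\gamma)\cdot\sigma_\xi(\gamma)\big(c_{\xi'\xi}(\delta)\big).
\end{equation}
Fix a characteristic finite index subgroup $L$ of $F$, contained in $N$, on which all germs in $\Omega$ are defined, and such that $\tau(g)\in\Gamma_0$ for every twist $\tau$ and every $g\in L$ in its domain. For $\gamma=\tau_y^X(g)$ with $g\in L$, and for $\eta\in\Omega$, formula \eqref{eq:action} gives
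\begin{equation}\label{eq:edge}
\sigma_{\eta y^{-1}}(\gamma)=\ad(\eta(g))\sigma_\eta(\gamma),\qquad
\sigma_{\eta x^{-1}}(\gamma)=\sigma_\eta(\gamma)\ \text{ for }x\in X\setminus\{y\}.
\end{equation}

\section{Gluing}\label{sec:glue}

It remains to see how the components of $\hat R$ fit together. A \emph{test subgroup} for a twist $\tau$ is a non-abelian finitely generated subgroup of $[L\cap C,L\cap C]$, where $C$ is a free factor of rank $2$ or $3$ of the domain of $\tau$. By Propositions \ref{unique} and \ref{global}, distinct elements of $\Omega$ restrict to distinct non-abelian homomorphisms on any test subgroup. So the last claim of Lemma \ref{test} applies to them.

\begin{lemma}\label{words}
Let $\tau=\tau_y^X$ and $\xi,\xi'\in\hat\Omega$. There is a unique reduced word $w_\tau(\xi',\xi)=\eta_1^{\epsilon_1}\cdots\eta_k^{\epsilon_k}$ in the alphabet $\Omega$ such that
$$c_{\xi'\xi}(\tau(g))=\eta_1(g)^{\epsilon_1}\cdots\eta_k(g)^{\epsilon_k}$$
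for all $g$ in all test subgroups, and any one test subgroup determines it. Identify $\xi$ with $\xi'$ when this word is empty, and for each $\eta\in\Omega$ join $\eta y^{-1}$ to $\eta$ by an edge labelled $\eta$. The result is a tree $T_y$, and $w_\tau(\xi',\xi)$ labels the geodesic from $\xi'$ to $\xi$.
\end{lemma}

\begin{proof}
Fix a test subgroup $K_0\le C$. Form the graph described in the statement, but identifying $\xi$ with $\xi'$ when $\sigma_\xi\tau$ and $\sigma_{\xi'}\tau$ agree on $K_0$. By \eqref{eq:edge}, the label of any path from $\xi'$ to $\xi$ computes $c_{\xi'\xi}\circ\tau$ on $K_0$. By Lemma \ref{test}, distinct reduced words define distinct functions on $K_0$. This gives uniqueness, and shows that the graph is a forest.

To see that it is connected, apply Proposition \ref{structure} to $\phi\tau$ on $W=L\cap C$. For $\eta\in\Omega$, the group $\sigma_\eta\tau(W)$ fixes $\eta(W)$ pointwise. By Lemma \ref{descent}(a) and $(*)$, the homomorphism $\sigma_\eta\tau$ therefore agrees on $K_0$ with an edge lift. Now consider a step $(\sigma,f)\in\mathcal P$ in one of the chains of Proposition \ref{structure}(b). If $f$ is abelian, then it is trivial on $K_0$. Otherwise $f\in\Phi(C)$, so $f$ is the restriction of some $\eta\in\Omega$. Since $\sigma$ and $\sigma_\eta\tau$ both fix $\eta(W)$, they are equal, and by \eqref{eq:edge} the step is the edge labelled $\eta$. Hence $\Omega$ lies in one component, and by \eqref{eq:edge} so does $\hat\Omega$.

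By uniqueness, the word does not change when $K_0$ or $C$ is enlarged. Elementary Nielsen moves show that the free factors of rank $2$ or $3$ of the domain of $\tau$ form a connected poset. So the word is independent of the test subgroup.
\end{proof}

Given a basis $X$, write $\xi\sim_X\xi'$ if $w_{\tau_y^X}(\xi',\xi)$ is empty for all $y\in X$. Let $T_X$ be the graph with vertex set $\hat\Omega/\!\sim_X$ and an edge from $\eta y^{-1}$ to $\eta$ for each $(\eta,y)\in\Omega\times X$.

\begin{lemma}\label{tree}
$T_X$ is a tree.
\end{lemma}

\begin{proof}
By \eqref{eq:edge} there is a map $T_X\to T_y$ which collapses the edges $(\eta,x)$ with $x\ne y$ and is injective on the other edges. So no embedded cycle can contain an edge $(\eta,y)$, and $T_X$ is a forest.

Let $d_x$ denote distance in $T_x$. Fix $\xi,\xi'$ and distinct $x,y\in X$, and write $w_{\tau_y}(\xi',\xi)=\eta_1^{\epsilon_1}\cdots\eta_k^{\epsilon_k}$. We claim that
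\begin{equation}\label{eq:between}
d_x(\xi',\eta_1)+d_x(\eta_1,\eta_2)+\dots+d_x(\eta_k,\xi)=d_x(\xi',\xi).
\end{equation}
Let $g,h$ lie in a common test subgroup for $\tau_x$ and $\tau_y$, and put $\gamma=\tau_x(g)$. Since $\sigma_\eta(\gamma)$ fixes $\eta(h)$, equations \eqref{eq:cocycle} give
$$c_{\xi'\xi}\big(\tau_x(g)\tau_y(h)\big)=c_{\xi'\eta_1}(\gamma)\,\eta_1(h)^{\epsilon_1}\,c_{\eta_1\eta_2}(\gamma)\cdots\eta_k(h)^{\epsilon_k}\,c_{\eta_k\xi}(\gamma).$$
Expand the right side by Lemma \ref{words} as a word in the symbols $\eta(g)$ and $\eta(h)$. It is reduced, because the $\eta_i$ are distinct edges of a geodesic. The number of symbols $\eta(g)^{\pm1}$ in it is the left side of \eqref{eq:between}. As $\tau_x(g)$ and $\tau_y(h)$ commute, we may exchange their roles. This gives a reduced word for the same element with exactly $d_x(\xi',\xi)$ such symbols. By Lemma \ref{test} the two words are identical, which proves \eqref{eq:between}.

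We now join $\xi'$ to $\xi$ in $T_X$, by induction on $d=\sum_{x\in X}d_x$. If $d(\xi',\xi)>0$, choose $y$ and an edge of the geodesic from $\xi'$ to $\xi$ in $T_y$, with label $\eta$. Let $a,b$ be the points $\eta y^{-1},\eta$, in the order in which the geodesic meets them. For $x\ne y$ they give the same vertex of $T_x$, and by \eqref{eq:between} it lies between $\xi'$ and $\xi$. Hence $d(\xi',a)+d(b,\xi)=d(\xi',\xi)-1$, while $a$ and $b$ are adjacent in $T_X$.
\end{proof}

\begin{lemma}\label{basis}
The relation $\sim_X$ does not depend on $X$.
\end{lemma}

\begin{proof}
Fix $\xi,\xi'$, abbreviate $w(\tau)=w_\tau(\xi',\xi)$, and call $X$ \emph{good} if $\xi\sim_X\xi'$. For $z\in X_0$, write $\tau_{z^{-1}}$ for the twist of the basis in which $z$ has been inverted, and call $w(\tau_{z^{-1}})$ the \emph{left word} of $z$. For a word $w$ and $u\in F$, let $w\cdot u$ be the result of replacing each letter $\eta$ by $\eta\cdot u$.

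Let $y\in X_0$, let $X'$ be obtained by replacing another letter $x$ with $x'=xy^{-1}$, and denote the twists of $X'$ by $\tau'$. Then
$$\tau'_{x'}(g)=\tau_x(y^{-1}gy),\qquad \tau'_y(g)=\tau_y(g)\tau_x(g),\qquad \tau_{y^{-1}}(g)=\tau'_{y^{-1}}(g)\tau'_{x'}(g),$$
where in the last two identities $g\in\langle X_0\setminus\{x,y\}\rangle$. Also $\tau'_{x'^{-1}}=\tau_{x^{-1}}$ if $x\in X_0$, and the twists of the other letters are unchanged. The first identity gives $w(\tau'_{x'})=w(\tau_x)\cdot y^{-1}$. With \eqref{eq:cocycle}, the second then shows that $X$ is good if and only if $X'$ is. In that case the third shows that corresponding letters of $X_0$ and $X_0'$ have the same left words.

Now let $X$ be good and let $x,y\in X_0$ be distinct. Apply the moves
$$(x,y)\to(xy^{-1},y)\to(xy^{-1},yxy^{-1})\to(y^{-1},yxy^{-1}),$$
each of which is of the above type or inverse to one. In the last basis, the twist of the inverse of the second letter is $g\mapsto\tau_{x^{-1}}(y^{-1}gy)$. Hence $w(\tau_{y^{-1}})=w(\tau_{x^{-1}})\cdot y^{-1}$, and by symmetry $w(\tau_{x^{-1}})=w(\tau_{y^{-1}})\cdot x^{-1}$. So every letter $\eta$ of $w(\tau_{x^{-1}})$ satisfies $\eta\cdot y^{-1}x^{-1}=\eta$. This is impossible, since $\eta$ is injective on $\langle x,y\rangle$.

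Thus the left words are empty, and inverting a letter of $X_0$ also preserves goodness. The two kinds of moves connect all bases.
\end{proof}

\begin{named}{Theorem \ref{main}}
Let $n\ge7$ and $s\ge1$, and let $\Gamma<\Gamma_{n,s}$ have finite index. For every $m$, every homomorphism $\phi:\Gamma\to\Out(F_m)$ is induced by covering and gluing on a finite index subgroup of $\Gamma$.
\end{named}

\begin{proof}
Write $\sim$ for the relation $\sim_X$. A pair $(\gamma,\alpha)$ takes $\sim_X$ to $\sim_{\gamma X}$, so by Lemma \ref{basis} the action \eqref{eq:action} preserves $\sim$. By Lemma \ref{tree}, identifying equivalent vertices of $\hat R$ gives a tree $T$. The group $G$ acts on $T$ cocompactly, with trivial edge stabilizers.

The stabilizer $J$ of an equivalence class is thus a free factor of $G$, and acts freely on the class with finitely many orbits. Embed the class equivariantly in a tree on which $J$ acts freely and cocompactly, and make these choices $G$-equivariantly. Let $\hat Y$ be the disjoint union of the chosen trees. Then $\hat R\cup_{\hat\Omega}\hat Y$ is a tree on which $G$ acts freely. Setting $Y=G\backslash\hat Y$, we get
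$$G=\pi_1(\tilde R\cup_PY).$$

Let $\gamma\in\Gamma_0$ and let $\alpha$ be a lift of $\phi(\gamma)$. The permutation of $\hat\Omega$ defined by $(\gamma,\alpha)$ preserves the partitions into components of $\hat R$ and into components of $\hat Y$. All these components are trees. So it extends to $\alpha$-equivariant self-maps of $\hat R$ and $\hat Y$, unique up to equivariant homotopy relative to $\hat\Omega$. These descend to actions of $\Gamma_0$ on $(\tilde R,P)$ and $(Y,P)$ by homotopy equivalences, which together induce $\phi$. By \eqref{eq:action}, the action on $\tilde R$ is by the lifts that fix $P$.

It remains to show that the action on $(Y,P)$ is inert. Let $\xi\sim\xi'$, and let $J$ be the stabilizer of their class. Then $\sigma_\xi(\Gamma_0)$ preserves $J$, and $c_{\xi'\xi}$ takes values in $J$. Let $\gamma\in\Gamma_0$ act on $J*\langle z,z_1,z_2\rangle$ by $\sigma_\xi(\gamma)$ on $J$, by $z\mapsto zc_{\xi'\xi}(\gamma)$, and trivially on $z_1,z_2$. This is an action by \eqref{eq:cocycle}, and $\gamma$ acts by an inner automorphism only if it acts trivially.

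If $g$ lies in a test subgroup for $\tau$, then $\tau(g)$ acts trivially. Indeed $c_{\xi'\xi}(\tau(g))=1$, and $\sigma_\xi(\tau(g))$ fixes each $j\in J$ because $j\xi\sim\xi$. By Lemma \ref{inert}, every Nielsen automorphism has a non-trivial power $\nu$ such that $\sigma_\xi(\nu)$ is the identity on $J$ and equals $\sigma_{\xi'}(\nu)$. Let $\xi'$ run over representatives of the finitely many $J$-orbits in the class. A common power then has a lift that fixes the class pointwise, and so acts trivially on the corresponding component of $(Y,P)$. There are finitely many components.
\end{proof}

\section{Properties of $\phi$}\label{sec:prop}

\begin{proof}[Proof of Theorem \ref{properties}]
If $s=0$, replace $\Gamma$ by its preimage in $\Aut(F)$. So we may apply the preceding sections, and $\tilde R$ is non-empty because $\phi$ is not inert.

The fundamental group $B$ of a component of $\tilde R$ is both a free factor of $G$ and a finite index subgroup of $F$. Its conjugacy class is $\phi(\Gamma_0)$-invariant, and $\Gamma_0$ acts on it by restriction from $F$. Exponential growth passes from $F$ to $B$, and from $B$ to $G$. This proves (1).

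If $B\ne G$, we have the first alternative of (2). If $B=G$, we have the second. In that case $\phi$ kills a finite index subgroup of the kernel $F^s$ of $\Gamma_{n,s}\to\Out(F)$, so it is not injective when $s\ge1$.

For (3), we have $\hat\Omega=\Omega$, and $\phi$ kills $\Inn(F)$. Choose $L$ so that $\ad(L)\le\Gamma_0$. Then $\sigma_\eta(\ad(g))=\ad(\eta(g))$ for $g\in L$ and $\eta\in\Omega$. Given a basis $X$ and $y\in X$, put $X'=y^{-1}Xy$. One checks on the letters of $X'$ that
$$\ad(g)\,\tau_y^X(g)=\tau_y^{X'}(y^{-1}gy).$$
So if $\eta\sim\eta'$, then $\sigma_\eta$ and $\sigma_{\eta'}$ agree on $\ad(g)$ for all $g$ in a test subgroup. Hence $\eta$ and $\eta'$ agree on that subgroup, and are equal.

Therefore $\hat R=T$ is a tree, which means that $F$ acts freely and transitively on $\Omega$. For $\omega\in\Omega$, the homomorphism $f_\omega$ of Proposition \ref{global} is then an isomorphism from a finite index subgroup $B<F$ onto $G$. Let $\gamma\in\Gamma$ and let $\alpha$ be a lift of $\phi(\gamma)$. We have $\alpha\omega\gamma^{-1}=\omega\cdot u$ for some $u\in F$. So $f_\omega^{-1}\alpha f_\omega$ agrees with $\ad(u)\gamma$ on a finite index subgroup of $B$, and by uniqueness of roots on all of $B$.
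\end{proof}

\noindent{\bf The remaining question.} The maps induced by covering and gluing can fail to be type-preserving in only limited ways: by Theorem \ref{properties}, a fully irreducible element of $\Aut(F_n)$ may become reducible, but it keeps its exponential growth unless the map is inert. The one part of Theorem \ref{main} that is not obtained by manipulating graphs is the action on $Y$.

For $s=1$, an inert homomorphism factors through a finite index subgroup of the quotient of $\Aut(F_n)$ by the $k$-th powers of Nielsen automorphisms, for some $k$. These quotients are infinite for large $k$ \cite{BV03}, so such a homomorphism does not have finite image for formal reasons. The following question is the analogue of one asked for surfaces in \cite{AS}.

\begin{question}\label{q}
For large $n$, does every inert homomorphism from a finite index subgroup of $\Gamma_{n,s}$ to $\Out(F_m)$ have finite image?
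\end{question}

\noindent A positive answer would allow the action on $Y$ in Theorem \ref{main} to be taken trivial.

\end{document}
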